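\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\C}{\mathbf C}
\newcommand{\X}{\mathcal X}
\newcommand{\M}{\mathcal M}
\newcommand{\HH}{\mathcal H}
\newcommand{\Sy}{\mathcal S}
\newcommand{\ol}{\omega_{\log}}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Asymptotic expansion of the Bergman kernel\\
at points of finite type in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Bergman kernel of a bounded pseudoconvex domain has a complete asymptotic expansion along the normal at every smooth boundary point of finite type, in every dimension. The kernel is the Laplace transform of an amplitude which is expanded in fractional powers of the frequency and in integer powers, possibly negative, of its logarithm. The logarithmic series have canonical sums, so that the expansion is meaningful to every order. The same result holds for Bergman kernels with a large plurisubharmonic weight.
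\end{abstract}

\section{Introduction}

This paper gives a complete asymptotic expansion of the Bergman kernel along the normal at an arbitrary point of finite type. No restriction is placed on the dimension, and no symmetry, convexity or homogeneity is assumed.

For a domain $\Omega\subset\C^{n+1}$, let $A^2(\Omega)$ be the space of square integrable holomorphic functions. Its reproducing kernel $K(\zeta,\zeta')$ is the \emph{Bergman kernel}, and we write $K(\zeta)=K(\zeta,\zeta)$.

In the strictly pseudoconvex case the leading term of $K$ was found by H\"ormander \cite{hor}. Fefferman \cite{fef} and Boutet de Monvel and Sj\"ostrand \cite{bos} then proved that
\[
K=\varphi_1r^{-n-2}+\varphi_2\log r,
\]
where $r>0$ is a defining function and $\varphi_1,\varphi_2$ are smooth up to the boundary.

At weakly pseudoconvex points much less is known. Kamimoto \cite{kam1} expanded the kernel of certain tube domains in $\C^2$ by means of a real blowing-up. Hsiao and Savale \cite{hs} obtained the expansion in transversal directions for all domains of finite type in $\C^2$, and they describe the problem in higher dimensions as wide open. There the leading term is known at h-extendible points \cite{bsy}, and the order of growth is known for certain models defined by holomorphic functions \cite{cl}. Herbort \cite{her} discovered that the growth can involve the \emph{reciprocal} of a logarithm. Kamimoto \cite{kam2} found a full expansion containing such terms for models with torus symmetry. For semipositive line bundles, full expansions were proved on Riemann surfaces by Marinescu and Savale \cite{ms}, and at a class of quasihomogeneous points by Chiang \cite{chi}.

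A general point of finite type has no nondegenerate homogeneous model. Our main idea is to replace the rescaling of coordinates by a degeneration of $\C^n$ to a divisor with normal crossings. The degeneration is constructed from the orders of contact of holomorphic curves. The kernel at a fixed frequency concentrates on a part of this family which can be compactified, and the problem becomes one of inverting a finite Gram matrix. Powers of the logarithm come from the strata of the divisor. We invert the matrix with a loss smaller than any power of the radius of localization, and this makes the logarithmic series summable.

The method draws on several earlier ideas. Section 3 starts from D'Angelo's description of orders of contact by families of ideals \cite{dan}. Section 5 adapts Kohn's multipliers \cite{koh}, an argument of Diederich and Forn\ae ss \cite{df}, and the weighted estimates of Berndtsson and Charpentier \cite{bc}. Section 6 uses expansions of fibre integrals as in Barlet \cite{bar}, a filtration modelled on the weight filtration of Hodge theory \cite{sch}, and a passage to frequencies in the spirit of Kashiwara \cite{kas}.

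The main theorem is stated in Section 2. Three sections prepare its proof: we resolve the order of contact in Section 3, construct the model family in Section 4, and prove a localization lemma in Section 5. In Section 6 the theorem is reduced to two propositions (\S6.1), which are proved in \S6.2--6.6. Section 7 treats weighted Bergman kernels.

\section{Statement of main result}

Let $\Sy$ be the class of locally bounded measurable functions $b$ on $[2,\infty)$ with the following property. There are integers $q\ge1$, $j_0$, $k_j$ and constants $c_{jk}$ such that, for every $N$,
\begin{equation}\label{class}
b(\sigma)=\sum_{j_0\le j\le Nq}\sigma^{-j/q}
\sum_{k_j\le k\le\log\sigma}\frac{c_{jk}}{(\log\sigma)^k}+O(\sigma^{-N})
\qquad(\sigma\to\infty),
\end{equation}
and, for every $j$ and every $\eps>0$,
\begin{equation}\label{gevrey}
|c_{jk}|\le C_{j,\eps}\,(k!)^{\eps}\qquad(k\ge0).
\end{equation}

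\begin{thm}\label{main}
Let $\Omega\subset\C^{n+1}$, $n\ge1$, be a bounded pseudoconvex domain. Suppose that $\partial\Omega$ is $C^\infty$ near $\zeta^0$ and of finite type at $\zeta^0$ in the sense of D'Angelo. Let $\mathbf n$ be the inner unit normal at $\zeta^0$. Then
\begin{equation}\label{exp}
K(\zeta^0+\delta\mathbf n)=\int_2^\infty e^{-2\delta\sigma}b(\sigma)\,d\sigma+g(\delta),
\end{equation}
where $b\in\Sy$ and $g(\delta)\sim\sum_{j\ge0}g_j\delta^j$ as $\delta\to0^+$. The expansion \eqref{class} of $b$ is unique, and depends only on the Taylor series of $\partial\Omega$ at $\zeta^0$.
\end{thm}

Let us explain the role of \eqref{gevrey}. A mere asymptotic series in $1/\log\sigma$ at the first power of $\sigma$ would hide all later powers. By \eqref{gevrey}, the terms with $k$ comparable to $\log\sigma$ are $O(\sigma^{-\infty})$. Each logarithmic series therefore has a sum which is well defined modulo $O(\sigma^{-\infty})$, and the $c_{jk}$ determine the whole singularity of $K$ along the normal.

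\medskip
\emph{Remarks.} 1. Since $K\ge c\delta^{-2}$ by \cite{ot}, the expansion of $b$ is not zero. Integrating its first logarithmic series gives
\[
K(\zeta^0+\delta\mathbf n)\sim\delta^{-a}\sum_{k\ge k_0}C_k(\log1/\delta)^{-k},
\qquad a\in\mathbf Q,\quad k_0\in\mathbf Z,\quad C_{k_0}>0.
\]

2. If $c_{jk}=0$ for all $k>0$, then \eqref{exp} is an ordinary expansion in $\delta^{1/q}$ and $\log\delta$, as in \cite{fef,hs}. Herbort's example \cite{her} shows that terms with $k>0$ cannot be omitted in general.

3. The theorem concerns a fixed point and its normal. We do not claim uniformity under tangential approach.

\medskip
\emph{Notation.} The letters $c,C$ denote positive constants which may change from line to line. We write $dd^c=i\partial\db$ and $|\partial g|^2=i\partial g\wedge\db g$, and abbreviate plurisubharmonic to psh. By \emph{H\"ormander's estimate} we mean the following \cite{hor,dem1}. On a Stein or projective manifold, let a line bundle have a possibly singular metric whose curvature dominates a continuous form $\theta\ge0$. Then a $\db$-closed form $g$ of bidegree $(\dim,1)$ with $\int|g|_\theta^2<\infty$ equals $\db v$ for some $v$ with $\int|v|^2\le\int|g|^2_\theta$.

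\section{Resolution of the order of contact}

After a unitary motion, $\zeta^0=0$, the normal is $\{(z,w)=(0,-\delta)\}$, and near $0$
\[
\Omega=\{2\,\mathrm{Re}\,w+\Theta(z,\mathrm{Im}\,w)<0\},\qquad \Theta(0)=0,\quad d\Theta(0)=0.
\]
Fix an integer $T$ not less than the type. By adding to $w$ a polynomial in $z$, we arrange that the Taylor polynomial $\varphi$ of $\Theta(\cdot,0)$ of degree $T$ has no pure terms. For nonconstant germs of curves $\gamma$ at $0\in\C^n$, and for $z$ near $0$, we have
\begin{equation}\label{hyp}
\ord\varphi\circ\gamma\le T\ord\gamma,\qquad
dd^c\varphi(\xi)\ge-C|\xi||\partial\varphi(\xi)|-C|z|^{T-1}|\xi|^2.
\end{equation}
The second inequality comes from $dd^cr(\xi)\ge-C|\xi||\partial r(\xi)|$, which holds on a pseudoconvex boundary $\{r=0\}$. These are the only properties of $\varphi$ needed before \S6.6.

\begin{lemma}\label{lead}
Let $\gamma(s,p)\not\equiv0$ be holomorphic, where $p$ lies in a connected manifold and $\gamma(0,p)=0$. Let $Q(s,p)$ be the homogeneous part of $\varphi\circ\gamma$ of lowest degree in $(s,\bar s)$. Then the degree is an even number $2b$. The coefficient $e(p)$ of $|s|^{2b}$ is positive wherever $Q(\cdot,p)\not\equiv0$, and $\log e$ is psh.
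\end{lemma}

\begin{proof}
Apply \eqref{hyp} to $\lambda^{-\deg Q}\varphi(\gamma(\lambda s,p))$ and let $\lambda\to0$. The error terms tend to zero, so $Q$ is psh. As $Q$ has no pure terms in $s$, its circular mean is positive wherever $Q(\cdot,p)\not\equiv0$. This mean is the psh function $e(p)|s|^{2b}$, and hence $\log e$ is psh.
\end{proof}

\begin{proposition}\label{res}
There are a smooth projective modification $Y\to\C^n$, biholomorphic outside the origin, whose fibre over $0$ is a divisor $E=\bigcup E_i$ with simple normal crossings, and a divisor $D=\sum a_iE_i$ with $a_i\ge1$, such that
\[
\ord\varphi\circ\gamma=2\,\tilde\gamma\cdot D
\]
for every nonconstant germ $\gamma$ at $0$, with lift $\tilde\gamma$ to $Y$.
\end{proposition}

\begin{proof}
Put $\nu(\gamma)=\frac12\ord\varphi\circ\gamma$. Write $\varphi=h(f,f)$, where $h$ is a Hermitian form on $\C^N$ and $f$ is the vector of nonconstant monomials of degree at most $T$. Let $\mathfrak m$ be the ideal of the origin. For a subspace $\Lambda\subset\C^N$, let $I_\Lambda$ be generated by $\mathfrak m^T$ and the components of $f$ modulo $\Lambda$. Call $\Lambda$ isotropic if $h=0$ on $\Lambda\times\Lambda$.

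Write $f\circ\gamma=\sum v_js^j$. By Lemma \ref{lead}, $\nu(\gamma)$ is the first $j$ with $h(v_j,v_j)\ne0$, and the preceding $v_j$ span an isotropic subspace. Hence
\begin{equation}\label{dangelo}
\nu(\gamma)=\max\{\ord_\gamma I_\Lambda:\Lambda\text{ isotropic}\}.
\end{equation}

We first replace this real family of ideals by complex families. Let $Z$ be an irreducible subvariety of a Grassmannian in which the isotropic subspaces are Zariski dense. They form a non-pluripolar subset of $Z$. Indeed, the complexification of some component of this real algebraic set dominates $Z$, and so is submersive over $Z$ at a general real point.

Take a log resolution of the universal ideal $I$ on $\C^n\times Z^\circ$. Here $Z^\circ\subset Z$ is smooth, Zariski open, and so small that each component $G$ of the divisor of $I$ dominates it. Let $a$ be the multiplicity of $G$. Apply Lemma \ref{lead} to curves transversal to $G$ and contained in fibres over $Z^\circ$. If $b<a$, then \eqref{dangelo} forces $e$ to vanish over all isotropic $\Lambda$, which is impossible since $\log e$ is psh. Thus $\varphi$ vanishes to order at least $2a$ along each $G$, so that $|\varphi|\le C|I|^2$ locally. Consequently
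\[
\nu(\gamma)\ge\ord I_{\Lambda(s)}(\gamma(s))
\quad\text{for every curve $\Lambda(s)$ in $Z$ with $\Lambda(0)\in Z^\circ$.}
\]
By Noetherian induction, finitely many such $Z^\circ$ cover the isotropic subspaces. By \eqref{dangelo}, $\nu(\gamma)$ is the maximum of the right side over these families.

Regard $\gamma$ as a point over the algebraically closed valued field of convergent Puiseux series. We have shown that the relation $\nu(\gamma)\ge\ord x$ is definable in this field with parameters in $\C$. By Robinson's elimination of quantifiers \cite{rob}, it is a Boolean combination of inequalities between orders of polynomials in $\C[\gamma,x]$. Take $x$ with generic leading coefficient. It follows that $\nu(\gamma)$ depends only on $\ord_\gamma p$ for finitely many nonzero $p\in\C[z]$.

By \eqref{hyp}, $\nu(\gamma)$ is unchanged if we add to $\gamma$ a generic vector times $s^{(T+1)\ord\gamma}$. This replaces $\ord_\gamma p$ by the order along $\gamma$ of the ideal $\sum_\beta(\partial^\beta p)\mathfrak m^{(T+1)|\beta|}$, which contains a power of $\mathfrak m$. On a log resolution of these ideals and $\mathfrak m$, therefore, $\nu(\gamma)$ depends only on the intersection numbers $n_i$ of the lift of $\gamma$ with the components $\{y_i=0\}$ over the origin. Evaluating on a general curve with given $n_i$, we find
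\[
2\nu(\gamma)=\min\sum_i n_i(\alpha_i+\beta_i),
\]
where the minimum is over the monomials $y^\alpha\bar y^\beta$ of $\varphi$. So $2\nu$ is locally the order of a monomial ideal. The integral closures of these ideals are determined by $\nu$, and hence glue. Principalizing the resulting ideal gives $Y$ and a divisor, which is even by Lemma \ref{lead}.
\end{proof}

\medskip
We shall work on real blowings-up. Let $S$ be a divisor with simple normal crossings, with defining sections $s_i$ normed so that $|s_i|\le1$. Put $\varrho=\prod|s_i|$. For a Hermitian form $\omega$, put $\ol=\omega+\sum|\partial\log|s_i||^2$. Locally $S=\{x_0\cdots x_k=0\}$ with $x_i=r_ie^{i\theta_i}$. We call a function \emph{tame} if it is smooth in $r_i^{1/q}\ge0$, $\theta_i$ and the remaining coordinates, for a fixed integer $q$. The following facts hold near a compact $S$, for functions and for weights of metrics.

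\smallskip
(T1) If $g$ is tame, then $dd^cg$ has tame coefficients in the logarithmic frame $x_i\partial/\partial x_i$. On a face $\{r_i=0,\ i\in I\}$ it is the Levi form of the restriction of $g$, regarded as independent of $\log r_i$ for $i\in I$.

\smallskip
(T2) Let $g$ be continuous on $S$, and tame and psh on each component. Extend it locally by $\sum_{I\ne\emptyset}(-1)^{|I|+1}g|_{x_I=0}$, and patch by a partition of unity. The extension $\tilde g$ is tame and H\"older continuous. By (T1), $dd^c\tilde g\ge-C\varrho^c\ol$. All constants are controlled linearly by tame derivatives of $g$.

\smallskip
(T3) Suppose $h=\sum b_i\log|s_i|^2+(\text{smooth})$, with rational $b_i>0$, satisfies $dd^ch\ge c\omega$ off $S$. Put $h_i=h+b\log|s_i|^2$ with a small rational $b>0$, and $\vartheta_\eps=e^{\eps h}+\sum e^{\eps h_i}$. Differentiation gives, uniformly for $0<\eps\le1$,
\begin{equation}\label{theta}
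0\le\vartheta_\eps\le C\varrho^{c\eps},\qquad
dd^c\vartheta_\eps\ge c\eps^2\varrho^{C\eps}\ol.
\end{equation}
Such an $h$ exists on $Y$, since $Y\to\C^n$ is projective.

\begin{lemma}\label{gauge}
{\rm(i)} Let $y^0\in E$, let $y^a=\prod_{i\in I}y_i^{a_i}$ define $D$ at $y^0$, and let $g=\gcd_{i\in I}a_i$. Then
\[
\varphi=Q(y^{a/g})+o(|y^a|^2)\qquad(y\to y^0),
\]
where $Q$ is homogeneous of degree $2g$ on $\C$ and has mean $\psi(y^0)>0$ on the unit circle.

{\rm(ii)} There is a psh function $u$ on $\C^n$, smooth off $0$, such that $u-\log|y^a|^2$ is tame and continuous on $Y$ and equals $\log\psi$ on $E$. For $|z|\ge1/2$ it equals $N_0\log(1+|z|^2)-C$ with a positive integer $N_0$.
\end{lemma}

\begin{proof}
Every monomial of $\varphi$ has degree at least $2a_i$ in $(y_i,\bar y_i)$. Let $\varphi_I$ be the part of degree exactly $2a_i$ for all $i\in I$. Rescaling in \eqref{hyp} shows that $\varphi_I$ is psh. It is bounded on each coset of the connected torus $\{y^{a/g}=1\}$, and so is constant there. This gives the formula in (i). Proposition \ref{res} and Lemma \ref{lead}, applied to the curves $y_i=s$ $(i\in I)$, show that $\psi>0$ and that $\log\psi$ is psh on the stratum.

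On each $E_i$, including its intersections with the other components, $\psi$ is the mean in $\theta_i$ of the tame function $\varphi/|y^a|^2$. So $\log\psi$ defines a metric to which (T2) applies. Adding $C\vartheta_\eps$ with a small rational $\eps$ gives a psh function $u$ near $0$. A regularized maximum with $N_0\log(1+|z|^2)-C$ extends it to $\C^n$.
\end{proof}

On each open stratum, $\psi$ is a Taylor coefficient of $\varphi$, so it is a rational function of the point and its conjugate. Near $0$ we have
\begin{equation}\label{size}
|\varphi|\le Ce^u,\qquad c|z|^T\le e^u\le C|z|^2.
\end{equation}

\section{The model family}

Let $m$ be a multiple of all $a_i$. For a complex parameter $t$, put
\[
\Phi=|t|^{-2m}\varphi,\qquad U=u-2m\log|t|,\qquad F=y^a/t^m.
\]
For $t>0$ we write $\sigma=t^{-2m}$ and $L=\log(1/t)$.

The variety $Y$ is the blowing-up of an $\mathfrak m$-primary ideal $\mathfrak a$. Blow up $\mathfrak a+(t^M)$ in $\mathbf P^n\times\C$, with $M$ large, and normalize. In the chart where $\mathfrak a$ generates this ideal, the map to $Y$ is holomorphic. At the other points of $t=0$ we have $e^U\to0$. Thus the ideal $(y^a,t^m)$ on that chart extends by $(t^m)$, and we principalize it. Finally, apply the semistable reduction theorem \cite{kkms}, which replaces $t$ by a root and $m$ by a multiple.

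We obtain a smooth projective modification $\X\to\mathbf P^n\times\C$, biholomorphic outside the origin, whose central fibre $S=\{t=0\}=\bigcup X_i$ is reduced with simple normal crossings. Put $X_I=\bigcap_{i\in I}X_i$, and let $X_I^\circ$ be the open stratum. Let $A$ be the polar divisor of $F$ plus $N_0$ times the hyperplane at infinity. Then
\[
v=\log(1+e^U)
\]
defines a continuous semipositive metric on $\mathcal O(A)$.

From now on, tameness and $\ol$ refer to $(\X,S)$, so that $\varrho\asymp|t|$. Let $\omega_1$ be the Fubini--Study form on $|z|\ge1$ and zero elsewhere. Cutting off a local potential in $z$ gives $h$ as in (T3), except that now $dd^ch\ge c\omega-C\omega_1$. Accordingly, the lower bound in \eqref{theta} acquires the term $-C|t|^{c\eps}\omega_1$. In particular, $\vartheta_{1/L}$ is uniformly bounded on the fibre over $t>0$, and
\begin{equation}\label{energy}
dd^c\vartheta_{1/L}\ge cL^{-2}\ol\qquad(|z|<1).
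\end{equation}

Let $R$ be large, and put $V_R=\{z:U(z,t)<2\log R\}$. This is a pseudoconvex set. Choose an integer $d\asymp R^2$ with $d>2|\Phi|$ on $\{U\le2\log R+2\}$. Define $\Phi_R$ as the regularized maximum of $\Phi$ and $d(U-2\log R-1)$ on that set, and as the second function outside it. Then $\Phi_R=\Phi$ on $V_R$. By \eqref{size}, $\Phi_R$ is a tame metric on $\mathcal O(dA)$, and each of its tame derivatives is $O(R^C)$.

\begin{lemma}\label{family}
{\rm(i)} As $t\to0^+$, the function $\Phi$ has a continuous limit $\Phi_0$ on $S\setminus A$, which is psh on each stratum. On $X_I^\circ\setminus A$ it is a regular rational function of the point and its conjugate. On $V_R$ we have $dd^c\Phi\ge-R^Ct^c\ol$.

{\rm(ii)} With $r=R^{-C_0}$ and $C_0$ large, there is a continuous metric $\Psi$ on $\mathcal O(dA)$ over $\mathcal U=\{|t|<r\}\subset\X$ such that $dd^c\Psi\ge\omega_1$ and $|\Psi-\Phi_R|\le1$ for $0<t<r$. Its local weights have bounded oscillation on balls of radius $R^{-C}$, and $|\Psi-d\,v|\le Cd\log R$ on $S$.
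\end{lemma}

\begin{proof}
Locally off $A$ we have $|z|^T\le C|t|^{2m}$, so logarithmic derivatives of $z$ are $O(|t|^{2m/T})$. By \eqref{hyp}, the Levi form of $\Phi$ along the fibres is therefore nonnegative at $t=0$. Take coordinates with $t=\prod_{i\in I}x_i$. By (T1), the boundary value of $\Phi$ is locally convex on the connected torus $\sum\theta_i=0$, and so is constant there. Thus it descends to a psh function on $X_I^\circ$, which is a finite sum of Taylor coefficients of $\varphi$. The last assertion in (i) follows from tameness.

The same argument gives a limit of $\Phi_R$ on $S$, semipositive on each component. Extend this limit by (T2), using the coordinates $(z,t)$ away from the origin, so that the extension equals $\Phi_R$ for $|z|\ge1$. Add $R^C\vartheta_\eps$, with $\eps$ small and fixed, and then choose $C_0$ large.
\end{proof}

\section{Localization lemma}

In this section we show that the kernel at the origin is concentrated where $e^U$ is at most a power of $L$. The geometric reason is the following.

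\begin{lemma}\label{null}
Let $M$ be a real analytic submanifold of $X_I^\circ$ on which $U$ is finite. At a dense set of points of $M$, every complex tangent vector $\xi$ of $M$ with $dd^c\Phi_0(\xi)=0$ satisfies $\partial U(\xi)=0$.
\end{lemma}

\begin{proof}
Put $\beta=dd^c\Phi_0\ge0$. We work near a point where $\mathcal K=TM\cap\ker\beta$ and its maximal complex subbundle have constant rank. If vector fields $\xi_1,\xi_2$ lie in $\mathcal K$ along $M$, then $\beta(\xi_1,\xi_2)$ vanishes to second order on $M$, by the Cauchy--Schwarz inequality. The identity $d\beta=0$ now shows that $\mathcal K$ is involutive.

Let $M'$ be the local CR orbit of our point in its leaf. It is a minimal generic submanifold of a complex manifold $V$, and it is tangent to the vectors $\xi$ in question. The form $\partial\Phi_0$ is closed on $M'$. Its primitive is a real analytic CR function, so it extends to a holomorphic function $f$ on $V$. After adjusting a constant, the psh function $\Phi_0-2\,\mathrm{Re}f$ on $V$ vanishes on $M'$ together with its differential. By Green's formula it vanishes on analytic discs attached to $M'$. These discs fill an open subset of $V$, by Tumanov's theorem \cite{tum}. Hence $\Phi_0$ is pluriharmonic on $V$.

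Polarizing, we get $\Phi_0(x,\bar y)=f(x)+\overline{f(y)}$ on $V\times V$, and $f$ is rational. This identity persists on the Zariski closure $V'$ of $V$ in $X_I$. Suppose that $V'$ meets $A$. Take a general arc $x(s)$ in $V'$ with $x(0)\in A$, so that $\Phi_0(x(s))$ is harmonic for $s\ne0$. By Lemma \ref{gauge}(i),
\[
\Phi_0(x(s))=Q(\eta(s))+o(|\eta(s)|^{2g}),\qquad \eta=y^{a/g}/t^{m/g},
\]
and $\eta(s)$ has a pole at $0$. The circular means then grow like a negative power of $|s|$, which is impossible for a harmonic function. So $V'$ is disjoint from $A$. The psh function $e^U$ is therefore constant on the compact variety $V'$.
\end{proof}

\begin{lemma}\label{kohn}
For each $\eta\in(0,1]$ there is a smooth $\lambda$ on $\X$, with $|\lambda|\le1$ and $dd^c\lambda\ge-\ol$, such that
\[
|\partial U|^2\le C\eta^c(2\ol+dd^c\lambda)+C\eta^{-1}(dd^c\Phi+Ct^c\ol)
\]
on the part $-1\le U\le0$ of each fibre over a small $t>0$. The constants do not depend on $\eta$ or $t$.
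\end{lemma}

\begin{proof}
It suffices to work in a small closed polydisc with algebraic coordinates, in which $F$ is a unit. Let $\mathcal Z$ be the set of unit logarithmic vectors tangent to the fibres, over the part $t\ge0$ of the real blowing-up of this polydisc. It is compact and semialgebraic. Put $g_0(\xi)=|dd^c\Phi(\xi)|+t$.

Let $\mathcal I$ consist of the continuous $g\ge0$ on $\mathcal Z$ for which there are $c,C$ with the following property. For every $\eta$, some $\lambda$ as in the statement satisfies
\[
g\le C\eta^c(2\ol+dd^c\lambda)+C\eta^{-1}g_0.
\]
The class $\mathcal I$ is closed under sums and under passage to smaller functions. It is closed under roots, since $g^{1/k}\le\eta_1+\eta_1^{1-k}g$. By the \L ojasiewicz inequality, if $g\in\mathcal I$ is semialgebraic, then $\mathcal I$ contains every continuous semialgebraic function $g'\ge0$ vanishing on $\{g=0\}$.

There is also a rule for differentiation. Let $\chi\ge0$ be continuous and let $\rho$ be a real polynomial in the coordinates. Then
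\begin{equation}\label{rule}
\chi|\rho|\in\mathcal I\quad\Longrightarrow\quad\chi|\partial\rho|^2\in\mathcal I.
\end{equation}
Indeed, cut off $\rho$ outside the polydisc and take $\lambda=c(\rho^2+\eta_1^2)^{1/2}$. Where $|\rho|\le\eta_1$, we have $|\partial\rho|^2\le C\eta_1(2\ol+dd^c\lambda)$. Elsewhere $\chi|\partial\rho|^2\le C\eta_1^{-1}\chi|\rho|$. We take $\eta_1$ to be a small power of $\eta$.

Let $B=\{t=0,\ \partial U(\xi)=0\}$, a semialgebraic set, and put $\chi=\mathrm{dist}(\cdot,B)$ (or $\chi=1$ if $B$ is empty). Among the semialgebraic $g\in\mathcal I$ with $g\ge g_0$, choose one for which the projection $M\subset S$ of $\{g=0\}\setminus B$ has least dimension.

Suppose $M\ne\emptyset$, and let $\rho_j$ generate the ideal of its real Zariski closure. Then $\chi|\rho_j|\in\mathcal I$, so $g+\sum\chi|\partial\rho_j|^2\in\mathcal I$ by \eqref{rule}. By minimality, this function gives a subset of $M$ of the same dimension. That subset contains a relatively open piece of the regular locus of the Zariski closure, lying in one $X_I^\circ$. At every point of this piece there is a complex tangent vector which is null for $dd^c\Phi_0$ and is not annihilated by $\partial U$. This contradicts Lemma \ref{null}.

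Hence $M=\emptyset$ and $\chi\in\mathcal I$. Since $|\partial U|\le C\chi^{1/q}$, the lemma follows.
\end{proof}

For a weighted Bergman space on an open set containing $0$, let $P$ be the orthogonal projection and $\kappa$ the reproducing kernel at $0$. A \emph{word} is a function
\[
W=P\alpha_1P\alpha_2\cdots P\alpha_j\kappa\qquad(j\ge0),
\]
where the $\alpha_i\in C_0^\infty(\C^n)$ are fixed and act by multiplication.

\begin{lemma}\label{loc}
There are $p_0,\eps_0>0$ such that the following hold for each word, uniformly for $L^{p_0}\le R\le t^{-\eps_0}$.

{\rm(i)} For the space $A^2(V_R,e^{-\Phi})$, the norm of $W$ over $\{U>2\log R-\frac12\}$ is $O(t^\infty)$.

{\rm(ii)} Modulo $O(t^\infty)$, the value $W(0)$ is independent of $R$, and is the same for $A^2(V_R,e^{-\Phi})$ and $A^2(\C^n,e^{-\Phi_R})$.
\end{lemma}

\begin{proof}
Put $t'=R^{1/m}t$. Then $U(\cdot,t')=U(\cdot,t)-2\log R$ and $\Phi(\cdot,t)=R^2\Phi(\cdot,t')$. Apply Lemma \ref{kohn} at $t'$ with $\eta=1/R$, and consider the uniformly bounded function
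\[
\mu=L^{-2}\lambda(\cdot,t')+C\vartheta_{1/L}(\cdot,t')+C\vartheta_{1/L}(\cdot,t).
\]
If $\eps_0$ is small, \eqref{energy} and Lemma \ref{family}(i) show that $\Phi+\mu$ is psh on $V_R$, and that
\[
dd^c(\Phi+\mu)\ge cR^cL^{-2}|\partial U|^2\qquad\text{where }U>2\log R-1.
\]

Let $w=L^2\max(U-2\log R+1,0)$, which is psh, and let $f=Pg$. For $p_0$ large, H\"ormander's estimate with weight $\Phi+\mu+2w$ gives $f_1$ such that $e^{2w}f-f_1$ is holomorphic and $\|e^{-w}f_1\|\le\frac12\|e^wf\|$. Pairing this holomorphic function with $f-g$ yields
\[
\|e^wPg\|\le3\|e^wg\|.
\]
By the mean value property, $\kappa=Pg$ with $g$ supported in $|z|<t^C$ and $\|g\|\le t^{-C}$. Hence $\|e^wW\|\le t^{-C}$, which proves (i).

Let $P'$ be the projection for a larger $V_{R'}$, or for $(\C^n,\Phi_R)$, and extend functions on $V_R$ by zero. Then $P'g=P'Pg$, because holomorphic functions restrict to $V_R$. Suppose that $Pg$ is a word. By (i), a cutoff in $U$ and H\"ormander's estimate, $Pg$ is within $O(t^\infty)$ of the larger Bergman space. Thus $P'g=Pg+O(t^\infty)$. Assertion (ii) follows by induction on the length of the word.
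\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection{Two propositions and the proof of the theorem}

By Lemma \ref{loc}, the value $W(0)$ of a word is a function of $\sigma=t^{-2m}$, well defined modulo $O(\sigma^{-\infty})$.

\begin{proposition}\label{words}
For every word, $W(0)\in\Sy$. The integer $q$ in \eqref{class} can be chosen independently of the word.
\end{proposition}

\begin{proposition}\label{deriv}
There are $\eps\in(0,1)$ and $C$ such that, for all integers $p,p'\ge0$,
\[
\partial_w^{p'}\partial_{\bar w'}^{p}K((0,w),(0,w'))\Big|_{w=w'=-\delta}
=\sum_i\delta^i\int_2^\infty e^{-2\delta\sigma}b_i(\sigma)\,d\sigma
+O(\delta^{-p-p'+\eps p-C}).
\]
The sum is finite. Each $b_i$ is a finite linear combination of functions $\sigma^jW(0)$, $j\in\mathbf Z$, determined by $p$, $p'$ and the Taylor series of $\Theta$.
\end{proposition}

We first deduce the theorem. Modulo $O(\sigma^{-\infty})$, an element of $\Sy$ can be represented by a smooth function whose derivatives all lie in $\Sy$. To see this, use a smooth cutoff in $k/\log\sigma$ and Borel's construction in $j$. Thus the factors $\delta^i$ above can be removed by integration by parts.

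Write $K(\delta)=K(\zeta^0+\delta\mathbf n)$. Its derivative of order $2p$ is a sum of mixed derivatives. By Hermitian symmetry, we may assume that each has order at least $p$ in $\bar w'$. Integrating $2p$ times gives
\[
K(\delta)=\int_2^\infty e^{-2\delta\sigma}b^{[p]}(\sigma)\,d\sigma
+(\text{polynomial})+O(\delta^{\eps p-C}),\qquad b^{[p]}\in\Sy.
\]

Suppose that $b\in\Sy$ has first nonzero term $c\sigma^{-1-a}(\log\sigma)^{-k}$. For large $l$, the $l$-th finite difference of its Laplace transform, with step $\delta$, is
\[
\pm\int_2^\infty e^{-2\delta\sigma}(1-e^{-2\delta\sigma})^lb\,d\sigma
\sim c'\delta^a(\log1/\delta)^{-k},\qquad c'\ne0.
\]
So the transform can be a polynomial plus $O(\delta^M)$ only if $a\ge M$. This proves uniqueness. It also shows that the expansions of the $b^{[p]}$ stabilize as $p\to\infty$. Any $b\in\Sy$ with the limiting expansion satisfies \eqref{exp}. \qed

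\subsection{Asymptotic expansion of the Gram forms}

Let $\mathcal N=K_\X\otimes\mathcal O(dA)$, with the metric given by $\Psi$ and $\omega$. Let $\M$ be the Hilbert space of its $L^2$ holomorphic sections over $\mathcal U$. These are the forms $f(z,t)\,dz\wedge dt$ with $f$ holomorphic for $t\ne0$ and $\|f\|^2=\int|f|^2e^{-\Psi}<\infty$.

By Lemma \ref{family}(ii), we can use Cauchy's formula on polydiscs of radius $R^{-C}$, with distinguished boundaries at distance at least $R^{-C}$ from the coordinate hyperplanes. This bounds a holomorphic section and its derivatives by $R^C$ times its $L^2$ norm away from those hyperplanes. The same holds on each stratum. We call these bounds the \emph{Cauchy estimates}.

Put $\HH=\M\ominus t\M$. For $t>0$, and for $\alpha=1$ or $\alpha\in C_0^\infty(\C^n)$, put
\[
B_t^\alpha(f,g)=\int_{\C^n}\alpha f(z,t)\overline{g(z,t)}e^{-\Phi_R},\qquad B_t=B_t^1.
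\]

\begin{lemma}\label{frame}
For $0<t_1\le R^{-C}$, restriction to $t=t_1$ is a bijection from $\HH$ onto the finite dimensional space $A^2(\C^n,e^{-\Phi_R})$. Moreover $\|f\|^2\le CB_{t_1}(f,f)$ on $\HH$.
\end{lemma}

\begin{proof}
The Cauchy estimates give $\|f\|\le R^C\|tf\|$. Hence $f=\Pi f+tJf$, where $\Pi$ is the projection onto $\HH$ and $\|J\|\le R^C$. The sections $f$ and $\Pi(1-t_1J)^{-1}f$ agree on $t=t_1$. By the Ohsawa--Takegoshi theorem \cite{ot}, every $L^2$ holomorphic function on this slice extends to $\M$ with a universal bound. This gives surjectivity, with the stated estimate. If $(t-t_1)g\in\HH$, then $\|tg\|\le t_1\|g\|$, so $g=0$. This gives injectivity.
\end{proof}

Let $S_k=\bigcup_{|I|=k}X_I$, so that $S_1=S$ and $S_{n+2}=\emptyset$. Put $\lambda_i=-\log|s_i|$ and $\ell=C_1\log R$, where $C_1$ is large. For a holomorphic section $f$ over $S_k$, define
\[
p_k(f)^2=\sum_{|I|\ge k}\int_{X_I\cap\{\lambda_j\le\ell,\ j\notin I\}}|f|^2\prod_{j\notin I}|s_j|^{-2}\,dV.
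\]
The Cauchy estimates give $\sup_{S_k}|f|\le R^Cp_k(f)$, with $C$ independent of $C_1$.

\begin{lemma}\label{gram}
For every $N$,
\[
B_t^\alpha=\sum_{j<N}t^{j/q}G_j^\alpha(L)+O(R^{C_N}t^{(N-1/2)/q})
\]
as forms on $\HH$. The $G_j^\alpha$ are polynomials of degree at most $n$, with coefficients $O(R^{C_j})$. The first one for $\alpha=1$ is $G(L)=\sum_{k=1}^{n+1}L^{k-1}G^{(k)}$, where
\begin{equation}\label{pencil}
|G^{(k)}(f,g)|\le\ell^Cp_k(f)p_k(g),\qquad
G^{(k)}(f,f)\ge c\,p_k(f)^2\ \text{ if }p_{k+1}(f)=0.
\end{equation}
Moreover $R^{-C}\|f\|\le p_1(f)\le R^C\|f\|$ on $\HH$.
\end{lemma}

\begin{proof}
Use a partition of unity, and coordinates with $t=x_0\cdots x_l$. Integrating out the angles and the remaining coordinates leaves
\[
\int_{r_0\cdots r_l=t}H(r)\,\frac{dr_1}{r_1}\cdots\frac{dr_l}{r_l}.
\]
Here $H$ is compactly supported and smooth in the $r_i^{1/q}$, with derivatives $O(R^C\|f\|\|g\|)$. The Mellin transform in $t$ is $\int H\prod r_i^{s-1}dr_i$. Integration by parts shows that it is meromorphic, has poles of order at most $l+1$ at $s=-j/q$, and decreases rapidly on vertical lines. Mellin inversion gives the expansion.

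To examine the pole at $0$, write each one-dimensional integral as
\[
\frac{e^{-\ell s/2}}{s}H(0)+\int_{e^{-\ell/2}}^\infty H(r)r^{s-1}dr
+\int_0^{e^{-\ell/2}}(H(r)-H(0))r^{s-1}dr.
\]
The coefficient of $s^{-k}$ uses the first term in at least $k$ variables, so it involves only the restrictions of $f,g$ to $S_k$. A product containing the third term gains $e^{-\ell/2q}$, which absorbs the loss $R^C$ in the Cauchy estimates. The other products are bounded by $\ell^Cp_k(f)p_k(g)$. If $f$ vanishes on $S_{k+1}$, this coefficient for $g=f$ is comparable to $\sum_{|I|=k}\int_{X_I}|f|^2\prod_{j\notin I}|s_j|^{-2}$. This proves \eqref{pencil}.

The last assertion follows from the Cauchy estimates and Lemma \ref{frame}, with $t_1$ a large negative power of $R$.
\end{proof}

\subsection{Extension to one stratum}

To invert $G(L)$, we must extend sections from $S_k$ with a loss of only $R^\eps$. We begin with a single stratum.

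We use the theorem of Abramovich and Karu \cite{ak}. After an alteration of the base and a modification of the total space, a projective fibration with geometrically integral generic fibre becomes \emph{weakly semistable}. This means that it becomes a flat toroidal morphism $\pi:X'\to Z$, with reduced fibres, smooth base and no horizontal boundary. The variety $X'$ then has rational Gorenstein singularities. The sheaves $R^i\pi_*K_{X'/Z}$ are locally free by \cite[Theorem 2.6]{kol}, applied to a toroidal resolution. Hence $\pi_*K_{X'/Z}$ commutes with restriction to fibres.

\begin{lemma}\label{fib}
Let $X$ be a component of some $X_I$. There are an alteration $X'\to X$ and a weakly semistable morphism $\pi:X'\to Z$ such that the pull-back of $\mathcal O(A)$ is $\pi^*A_Z$, with $A_Z$ big.
\end{lemma}

\begin{proof}
A line bundle with a continuous semipositive metric is big if the curvature is smooth and positive somewhere. So if $X$ is the strict transform of $\mathbf P^n$, we take $X'=Z=X$.

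Otherwise $X$ lies over the origin. Then, in a rational frame, $e^v=Q(x,\bar x)$ generically, with $Q$ rational. Let $\mathcal F$ be the field generated by the ratios $Q(\cdot,\bar y)/Q(\cdot,\bar y')$. Its algebraic closure in $\C(X)$ defines a fibration, which we make weakly semistable.

The function $Q(x,\bar x)/|Q(x,\bar x_0)|^2$ is constant on general fibres. Thus $\mathcal O(A)$ has a rational section whose squared norm comes from a rational function $Q_1(x,\bar x)^{-1}$ on $Z$. The divisor of this section is vertical. Since the fibres are reduced and equidimensional, comparison of the orders of the norm shows that this divisor is pulled back from $Z$. So the bundle and its continuous metric descend to $Z$.

Suppose that $\beta=dd^c\log Q_1$ is generically degenerate. Along a leaf of its kernel, $Q_1(x,\bar y)=f(x)\overline{f(y)}$ with $f$ rational. This identity persists on the Zariski closure of the leaf. Thus each point of an open set lies on a compact curve of $A_Z$-degree zero. The Hilbert scheme has countably many components, so one algebraic family of such curves dominates $Z$.

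Since $\beta\ge0$, the tangents of these curves lie in $\ker\beta$. Let $x_1$ be a coordinate along the curves on the total space of the family. Then $\partial_{x_1}\db\log Q_1=0$. By polarization, all functions in $\mathcal F$ are constant along the curves. This is impossible, because $\C(Z)$ is algebraic over $\mathcal F$.
\end{proof}

\begin{lemma}\label{one}
Let $X$ be a component of $X_I$, where $|I|=k-1\ge1$, and let $f\in\M$ vanish on $S_{k+1}$. For every $\eps>0$ there is a section $g$ of $\mathcal N$ on $X$, equal to $f$ on $X\cap S_k$, such that
\[
\int_{X\cap\{\lambda_j\le\ell,\ j\notin I\}}|g|^2\prod_{j\notin I}|s_j|^{-2}\le C_\eps R^\eps p_k(f)^2.
\]
\end{lemma}

\begin{proof}
By adjunction, sections of $\mathcal N$ on $X$ are top degree forms with values in $\mathcal O(dA)$ and logarithmic poles on the divisors $\Delta_j=X\cap X_j$. The residues of $f$ have no poles. By the Cauchy estimates, their $L^2$ norms are $O(p_k(f))$.

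Fix a sufficiently positive very ample bundle $\mathcal O(1)$ on $X$, with a basis of sections $e=(e_0,\dots,e_N)$ and $|e|=1$. We use the Ohsawa--Takegoshi--Manivel theorem \cite{dem2}. It says that a holomorphic top form $\beta$ on $\Delta_j$, with values in $\mathcal O(dA)(1)$, is the residue of a form $\tilde\beta$ with a simple pole on $\Delta_j$ and
\[
\int_X(1+\lambda_j)^{-2}|\tilde\beta|^2\le C\int_{\Delta_j}|\beta|^2.
\]
The constant is independent of the semipositive metric on $\mathcal O(dA)$. Summing over $j$, we get a vector $\tilde f$ of forms with the same residues as $fe$. Its norm over the region of integration in the statement is $O(\ell p_k(f))$.

The vector $\Xi=fe-\tilde f$ has no poles, and $\Xi\wedge e=-\tilde f\wedge e$. So the Cauchy estimates give $\|\Xi\wedge e\|\le C\ell p_k(f)$. It now suffices to find $g_1\in H^0(X,K_X\otimes\mathcal O(dA))$ with
\begin{equation}\label{koszul}
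\|\Xi-g_1e\|\le C_\eps R^{C\eps}\|\Xi\wedge e\|,
\end{equation}
for then we take $g=f-g_1$. We construct $g_1$ on the alteration $X'$ of Lemma \ref{fib}, and take its normalized trace.

Near $b_0\in Z$, choose holomorphic sections $x_1(b),\dots,x_l(b)$ of $\pi$ through smooth points of the fibres $X'_b$, such that evaluation at these points is an isomorphism on $H^0(X'_b,K_{X'_b})$. This is possible by base change. After a change of basis, $e_0\ne0$ at these points. Define $\Pi\Xi\in H^0(X'_b,K_{X'_b})$ by giving it the values $\Xi_0/e_0$ at the $x_i(b)$. This operation is holomorphic in $b$, and $\Pi(g_1e)=g_1$.

We claim that, for all $b$ near $b_0$ and all vectors $\Xi$ of sections of $K_{X'_b}(1)$,
\begin{equation}\label{fibre}
\sup_{X'_b}|\Xi-(\Pi\Xi)e|^2\le C\int_{X'_b}|\Xi\wedge e|^2.
\end{equation}
Otherwise there are $b_\nu\to b_0$ and $\Xi_\nu$ with supremum $1$ and $\Pi\Xi_\nu=0$, for which the right side tends to zero. Multiply by a basis of a sufficiently ample bundle on $X'$. The $\Xi_\nu$ then lie in a fixed vector bundle over $Z$, on which the supremum is a continuous norm, since $\pi$ is flat with reduced fibres. So a subsequence has a nonzero limit $\Xi$, with $\Xi\wedge e=0$ and $\Pi\Xi=0$. The first equation says that $\Xi=g_1e$, and the second gives $g_1=0$. This contradiction proves \eqref{fibre}.

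Let $s_Z$ define the toroidal boundary of $Z$. In toroidal coordinates, $K_{X'/Z}$ is generated by the relative logarithmic volume form. Its mass on $X'_b$ within a chart is at most $C(1+|\log|s_Z(b)||)^n$. So we may replace the left side of \eqref{fibre} by the integral over $X'_b$, at the cost of a factor $C_\eps|s_Z|^{-\eps}$. The twist by $dA$ plays no role here: it is trivial on the fibres, and the semipositive metric $\Psi$ is constant along them.

Patch the local operations by a partition of unity on $Z$, setting $g_2=\sum\chi_a\Pi_a\Xi$. Both $\Xi-g_2e$ and
\[
\db g_2=\sum_a\db\chi_a\wedge(\Pi_a\Xi-g_2)
\]
satisfy the preceding bound on each fibre. The form $\db g_2$ involves only antiholomorphic differentials of the base.

Since $A_Z$ is big, it has a metric $v'\le v$ with analytic singularities whose curvature dominates a K\"ahler form $\omega_Z$. The metric
\[
(1-\eps/d)\Psi+\eps v'=\Psi+\eps(v'-v)+O(\eps\log R)
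\]
has curvature at least $\eps\pi^*\omega_Z$. H\"ormander's estimate on a resolution of $X'$ therefore corrects $g_2$ to a holomorphic form. For its normalized trace $g_1$ we get
\[
\|\Xi-g_1e\|^2\le C_\eps R^{C\eps}\int_X|\Xi\wedge e|^2|s_*|^{-C\eps},
\]
where $s_*\not\equiv0$ is a fixed section of a line bundle on $X$. A small negative power of $|s_*|$ is integrable. By H\"older's inequality, the mean of $|s_*|^{-C\eps}$ on a ball of radius $R^{-C}$ is thus $O(R^{C'\eps})$. The sub-mean value inequality for $\Xi\wedge e$ on these balls gives \eqref{koszul}.
\end{proof}

\subsection{Extension to the family}

\begin{lemma}\label{approx}
Let $g$ be a holomorphic section of $\mathcal N$ on $S_k$, and let $0<\tau\le\ell^{-2}$. There is $f\in\M$ with
\[
p_1(f)\le\tau^{-C}p_k(g),\qquad p_{k+1}(f-g)\le\ell^C\tau^{1/2}p_k(g).
\]
\end{lemma}

\begin{proof}
We may assume that $p_k(g)=1$. On polydiscs of radius $R^{-C}$, extend $g$ holomorphically by inclusion and exclusion, and patch these extensions. We obtain a smooth extension $\tilde g$, with first derivatives $O(R^C)$ and
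\[
|\db\tilde g|\le R^C\mathrm{dist}(\cdot,S_k).
\]

Let $\chi$ be a fixed smooth function of the numbers $\lambda_i/\ell$, with the following properties. It is $1$ if at least $k$ of these numbers exceed $2$. It is $0$ if fewer than $k$ exceed $1$. It depends on each of them only in the interval $[1,2]$.

On $\mathrm{supp}\,\chi$, put $I=\{i:\lambda_i>\ell\}$, so that $|I|\ge k$. Let $x_I$ be a smooth local projection of $x$ to $X_I$ preserving the other $\lambda_j$. Then
\[
|\tilde g(x)|\le C|g(x_I)|+R^Ce^{-\ell}.
\]
The measure $|t|^{-2}dV$ is comparable to a product of the measures $d\lambda_i\,d\theta_i$ with the volume in the remaining coordinates. Writing $N(f)=\int_{\mathcal U}|f|^2|t|^{2\tau-2}$, we get $N(\chi\tilde g)\le\tau^{-C}$.

Put $\omega'=\omega+\ell^{-1}\sum e^{-\lambda_i/\ell}|\partial\lambda_i|^2$. Then
\begin{equation}\label{data}
\int|\db(\chi\tilde g)|^2_{\omega'}|t|^{\tau-2}\le\ell^C\tau^{1-k}.
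\end{equation}
Indeed, $|\db\chi|_{\omega'}\le C$, and on its support at most $k-1$ of the $\lambda_i$ exceed $2\ell$. Each of these contributes a factor $O(1/\tau)$. In the term $\chi\db\tilde g$, the distance to $S_k$ decays exponentially in the $k$-th largest $\lambda_i$, which is at least $\ell$. This absorbs $R^C$, and again leaves only $k-1$ factors $O(1/\tau)$.

Apply H\"ormander's estimate on $\C^n\times\{0<|t|<r\}$ with the weight
\[
\Psi+(1-\tau)\log|t|^2+c\tau\Bigl(h+c'\ell\sum e^{-\lambda_i/\ell}\Bigr).
\]
For small $c,c'$, its Levi form dominates a constant times $\tau\omega'$, and its last term lies between $\tau\log|t|-C$ and $C$. By \eqref{data}, we obtain $f\in\M$ with
\[
N(f-\chi\tilde g)\le\ell^C\tau^{-k},\qquad \|f\|^2\le N(f)\le\tau^{-C}.
\]

Finally, integrate over the region where $1/\tau\le\lambda_i\le2/\tau$ for $i\in I$ and $\lambda_j\le\ell$ for $j\notin I$. The normal variables contribute a factor comparable to $\tau^{-|I|}$. By the Cauchy estimates, $f$ and $\tilde g$ differ there from their values at $x_I$ by $O(R^C\tau^{-C}e^{-1/\tau})$, which is negligible. The bound on $N(f)$ gives the first assertion. For $|I|\ge k+1$ we have $\chi=1$ in this region, and the bound on $N(f-\chi\tilde g)$ gives the second.
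\end{proof}

\begin{lemma}\label{split}
For each $k\ge1$ and $\eps>0$, the following holds when $R$ is large. Every $f\in\HH$ agrees on $S_k$ with some $f'\in\HH$ such that $p_1(f')\le R^\eps p_k(f)$.
\end{lemma}

\begin{proof}
We identify $\HH$ with $\M/t\M$. The cases $k=1$ and $k\ge n+2$ are trivial, and we use descending induction. By the case $k+1$, we may assume that $f$ vanishes on $S_{k+1}$. Normalize $p_k(f)=1$.

The sections given by Lemma \ref{one} agree on intersections of strata. They define a section $g$ on $S_{k-1}$ with $p_{k-1}(g)\le R^\eps$. Lemma \ref{approx}, with $\tau=R^{-10\eps}$, gives $f_1$ such that
\[
p_1(f_1)\le R^{C\eps},\qquad p_k(f_1-f)\le R^{-3\eps}.
\]
By the case $k+1$, there is $f_2$ equal to $f_1$ on $S_{k+1}$, with $p_1(f_2)\le R^{-2\eps}$. Then $f-(f_1-f_2)$ vanishes on $S_{k+1}$, and its seminorm $p_k$ is at most $1/2$. Iterating gives $f'$ with $p_1(f')\le R^{C\eps}$. Since $\eps$ is arbitrary, the lemma follows.
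\end{proof}

\subsection{Proof of Proposition \ref{words}}

Give $\HH$ the Hilbert norm $p_1$. Write $\HH=\bigoplus\HH_k$, where $\HH_k=\ker p_{k+1}\ominus\ker p_k$. By Lemma \ref{split} and \eqref{pencil}, $G^{(k)}\ge cR^{-2\eps}$ on $\HH_k$. Also $G^{(k)}(\HH_i,\HH_j)=0$ unless $k\le\min(i,j)$. Let $D_L$ be multiplication by $L^{(k-1)/2}$ on $\HH_k$. Then
\[
D_L^{-1}G(L)D_L^{-1}=\bigoplus_kG^{(k)}|_{\HH_k}+O(\ell^C|L|^{-1/2}),
\]
also for \emph{complex} $L$. Renaming $\eps$, we conclude that for every $\eps>0$ and all large $R$, the matrix $G(L)$ is invertible for $|L|\ge R^\eps$, with inverse $O(R^C)$.

Let $\mathrm{ev}_t(f)=f(0,t)$. By the mean value property, $t^M\mathrm{ev}_t$ is holomorphic and $O(R^C)$ on $|t|<r/2$, for a fixed $M$. By Lemma \ref{frame}, the value of a word for $(\C^n,\Phi_R)$ is
\[
W(0)=\mathrm{ev}_t\,B_t^{-1}B_t^{\alpha_1}B_t^{-1}\cdots B_t^{\alpha_j}B_t^{-1}\,\mathrm{ev}_t^*.
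\]
Put $a=1/p_0$. Lemma \ref{gram}, the Neumann series and Lemma \ref{loc} give
\begin{equation}\label{rat}
t^{2M}W(0)=\sum_{j<N}t^{j/q}c_j^R(L)+O(t^{(N-1/2)/q})
\qquad(R^\eps\le L\le R^a).
\end{equation}
The left side is independent of $R$ modulo $O(t^\infty)$. Each $c_j^R$ is a rational function, bounded by $(R|L|)^{C_j}$ for $|L|\ge R^\eps$.

Let $2\eps<a$. We claim that there is $\theta=\theta(j,\eps)>0$ such that, for large $R$,
\begin{equation}\label{cauchy}
|c_j^R(L)-c_j^{2R}(L)|\le|L|^{C_j}e^{-\theta R^a}\qquad(|L|\ge R^{2\eps}).
\end{equation}
Assume this for the indices below $j$. Take $L\in[\theta'R^a,2\theta'R^a]$, with $\theta'$ so small that the earlier differences are $O(t^{(j+1)/q})$. Subtracting \eqref{rat} for $R$ and $2R$ shows that $c_j^R-c_j^{2R}=O(e^{-L/2q})$ on this interval.

The function $L^{-C_j}(c_j^R-c_j^{2R})$ is holomorphic and $O(R^C)$ on $|L|>(2R)^\eps$, including infinity. In this domain the harmonic measure of the interval, seen from any point with $|L|\ge R^{2\eps}$, is bounded below independently of $R$. Indeed, the interval has length comparable to its distance from $0$, and the logarithms of the three radii have fixed distinct ratios to $\log R$ in the limit. The two-constants theorem now gives \eqref{cauchy}.

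Write $c_j^R(L)=\sum_{k\ge-C_j}c_{jk}^RL^{-k}$. By \eqref{cauchy},
\begin{equation}\label{coef}
|c_{jk}^R-c_{jk}^{2R}|\le R^{2\eps(k+C_j)}e^{-\theta R^a}.
\end{equation}
So $c_{jk}^R$ has a limit $c_{jk}$ as $R\to\infty$ through powers of $2$. Summing \eqref{coef} gives $|c_{jk}|\le C^{k+1}(k!)^{2\eps/a}$ for $k\ge0$. Since $\eps$ is arbitrary, this is \eqref{gevrey}.

Finally, for a given $t$, take a power of two $R\asymp L^{2/a}$, and take $\eps=a/8$. Then $R^\eps\asymp L^{1/4}$, so the terms of $c_j^R(L)$ with $k>L$ have sum $O(t^\infty)$. By \eqref{coef}, replacing $c^R_{jk}$ by $c_{jk}$ for $k\le L$ costs $O(e^{-cL^2})$. Substituting in \eqref{rat} and using $\log\sigma=2mL$, we obtain \eqref{class}, with $2mq$ in place of $q$. \qed

\subsection{Proof of Proposition \ref{deriv}}

We construct an approximate representative of the functional $f\mapsto\partial_w^pf(0,-\delta)$ on $A^2(\Omega)$. Fix a small $\eps>0$, depending only on $\varphi$, and put
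\begin{gather*}
J=[\delta^{-1+\eps},\delta^{-1-\eps}],\qquad V=\{e^u<\delta^{1-2\eps}\},\\
\mathcal Q=\{|\mathrm{Re}\,w|<\delta^{1-4\eps},\ |\mathrm{Im}\,w|<\delta^{1-5\eps}\}.
\end{gather*}
For $\sigma\in J$ we have $V=V_R$ with $\delta^{-\eps}\le R^2\le\delta^{-3\eps}$. So Lemma \ref{loc} applies to $A^2(V,e^{-\sigma\varphi})$, whose norm we denote by $\|\cdot\|_\sigma$. Differentiating the identities which define $P$ and $\kappa$ gives
\begin{equation}\label{dsigma}
\partial_\sigma(Pg)=P\partial_\sigma g-P\varphi(g-Pg),\qquad\partial_\sigma\kappa=P\varphi\kappa.
\end{equation}
Thus derivatives of words are linear combinations of words. By \eqref{size}, $\varphi=O(\delta^{1-2\eps})$ and $|z|^T=O(\delta^{1-2\eps})$ on $V$.

\medskip
\emph{The amplitude.} Let $\Sigma(z,\bar z,w)$ be the formal solution of $\Sigma=\Theta(z,(2w+\Sigma)/2i)$. Then $\bar w=-w-\Sigma$ on $\partial\Omega$, to infinite order at $0$. The series $\Sigma-\varphi$ lies in the ideal $(z,\bar z)^{T+1}+(w,\varphi)(w,z,\bar z)$.

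Give weight $1$ to $w$, $\varphi$ and $\sigma^{-1}$, and weight $1/T$ to $z$ and $\bar z$. Then $e^{-\sigma(\Sigma-\varphi)}-1$ is a sum of monomials of weight $\mu\ge1/T$, each with at most $C_T\mu$ factors. For small $\eps$, such a monomial is $O(\delta^{\mu/2})$ on $J\times V\times\mathcal Q$. Let $\sum_iw^iE_i(\sigma,z,\bar z)$ be the truncation of $e^{-\sigma(\Sigma-\varphi)}$ at a large weight $N$. Define an operator $\mathcal T$ by
\[
a+\mathcal Ta=\sigma e^{\sigma\varphi}\sum_i\partial_\sigma^i\bigl(\sigma^{-1}\bar E_ie^{-\sigma\varphi}a\bigr).
\]

Put $\beta(\sigma)=\chi_0(\sigma)\sigma^pe^{-\sigma\delta}$. Here $\chi_0$ is supported in $J$, equals $1$ except within a factor $2$ of the endpoints, and satisfies $\sigma^i\chi_0^{(i)}=O(1)$. Set
\[
a(\sigma,\cdot)=\sum_{l<N}(-P\mathcal T)^l(\sigma\beta\kappa/\pi).
\]
By \eqref{dsigma}, this is a finite combination of terms $\beta^{(i)}\sigma^jW$. Each derivative in $\sigma$ contributes a factor $O(\delta^{1-2\eps})$, and so acts with weight $1$. Hence
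\begin{equation}\label{amp}
\|\partial_\sigma^la\|_\sigma=O(\delta^{-p-C+l(1-2\eps)}),\quad
\|P(a+\mathcal Ta)-\sigma\beta\kappa/\pi\|_\sigma=O(\delta^{-p-C+cN}).
\end{equation}
The same count of weights, with $\delta=1/\sigma$, shows that the coefficient of $\beta^{(i)}$ in $a(\sigma,0)$ is $O(\sigma^{i+C})$. These exponents $C$ are independent of $p$ and $N$.

Let $\chi(z)$ be a cutoff for $V$, equal to $1$ off the shell in Lemma \ref{loc}(i). Let $\chi_1(w)$ be a cutoff to $|w|\le\delta^{1-3\eps}$, equal to $1$ on half that disc. Put
\[
k(z,w)=\chi(z)\chi_1(w)\int e^{\sigma w}a(\sigma,z)\,d\sigma.
\]
On $\Omega\cap(V\times\mathcal Q)$ we have $|e^{\sigma w}|\le Ce^{-\sigma\varphi/2}$. Integration by parts in $\sigma$ and \eqref{amp} show that the integral is $O(\delta^\infty)$ in $L^2$ on the part of this set where $\chi_1\ne1$. Together with Lemma \ref{loc}(i), this gives $\|\db k\|=O(\delta^\infty)$. By H\"ormander's estimate, $k$ is within $O(\delta^\infty)$ of $A^2(\Omega)$.

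\medskip
\emph{The reproducing property.} We show that, for $f\in A^2(\Omega)$ of norm $1$,
\begin{equation}\label{repro}
\langle f,k\rangle=\partial_w^pf(0,-\delta)+O(\delta^{-p+\eps p-C}),
\end{equation}
with $C$ independent of $p$. Replace $f$ by
\[
f_1(z,w)=f(z,w-\delta^{N_1})\exp\bigl(-(w/\delta^{1-4\eps})^{4N_2}\bigr).
\]
We choose first $N_1$, and then $N_2$ and $N$, large. We write $\approx$ for equality up to a power of $\delta$ which these choices make as high as we wish. Then $\langle f,k\rangle\approx\langle f_1,k\rangle$ and $\partial_w^pf(0,-\delta)\approx\partial_w^pf_1(0,-\delta)$.

The function $f_1$ is $O(\delta^{-CN_1})$ up to the boundary of $\Omega\cap(V\times\mathcal Q)$. On the horizontal sides of $\mathcal Q$ it is $O(\exp(-c\delta^{-4N_2\eps}))$. Define
\[
\hat f(\sigma,z)=\frac1{2\pi i}\int_\Gamma f_1(z,w)e^{-\sigma w}\,dw,\qquad
\Gamma=\mathcal Q\cap\{\mathrm{Re}\,w=-C\delta^{1-2\eps}\}.
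\]
This is holomorphic in $z\in V$. We may move $\Gamma$ to the boundary arc of the slice $\Omega_z\cap\mathcal Q$, with an error $O(\delta^\infty)$. Indeed, the other exponential factors involved are at most $\exp(C\delta^{-3\eps})$. In particular, $\|\hat f\|_\sigma=O(\delta^{-CN_1})$.

Now remove $\chi_1$ from $\langle f_1,k\rangle$, and apply Stokes' formula on $\Omega_z\cap\mathcal Q$ in the form
\[
\int f_1e^{\sigma\bar w}dV(w)=\frac1{2i\sigma}\oint f_1e^{\sigma\bar w}dw.
\]
The left side of $\mathcal Q$ contributes a factor $\exp(-\sigma\delta^{1-4\eps})$, so only the arc in $\partial\Omega$ matters. On that arc, substitute $\bar w=-w-\Sigma$. Replace $w^ie^{-\sigma w}$ by $(-\partial_\sigma)^ie^{-\sigma w}$ and integrate by parts in $\sigma$. By Lemma \ref{loc}(i) and \eqref{amp}, we obtain
\[
\langle f,k\rangle\approx\int\frac\pi\sigma\langle\hat f,\chi(a+\mathcal Ta)\rangle_\sigma\,d\sigma
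\approx\int\beta(\sigma)\hat f(\sigma,0)\,d\sigma.
\]

For $z=0$, move $\Gamma$ to $\mathrm{Re}\,w=-\delta/2$. On this line and to its left in $\mathcal Q$, we have $f_1(0,w)=O(\delta^{-n-1})$. On the line,
\[
\int\beta(\sigma)e^{-\sigma w}d\sigma=\frac{p!}{(w+\delta)^{p+1}}+O(\delta^{(-1+\eps)(p+1)}).
\]
Closing the contour along $\partial\mathcal Q$ and using Cauchy's formula proves \eqref{repro}.

\medskip
\emph{Conclusion.} It follows that $\partial^p_{\bar w'}K(\cdot,(0,w'))|_{w'=-\delta}$ differs from $k$ by $O(\delta^{-p+\eps p-C})$ in $L^2(\Omega)$. Both functions are holomorphic on a ball of radius $c\delta$ about $(0,-\delta)$. So the derivative in Proposition \ref{deriv} equals
\[
\int\sigma^{p'}e^{-\sigma\delta}a(\sigma,0)\,d\sigma+O(\delta^{-p-p'+\eps p-C}).
\]
Replace each $W(0)$ by its representative in $\Sy$. By the bound on the coefficients of the $\beta^{(i)}$, we may then drop $\chi_0$ and integrate over $[2,\infty)$, within the same error. Expanding $\partial_\sigma^i(\sigma^pe^{-\sigma\delta})$ gives the stated form. \qed

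\section{Weighted Bergman kernels}

The same analysis gives a semiclassical expansion at every point of finite type.

\begin{thm}
Let $G\subset\C^n$ be a bounded pseudoconvex domain containing $0$. Let $\Theta$ be psh on $G$ and smooth near $0$, with $\Theta(0)=0$. Suppose that the hypersurface $2\,\mathrm{Re}\,w+\Theta(z)=0$ is of finite type at the origin. Then the Bergman kernel $K_\sigma$ of $A^2(G,e^{-\sigma\Theta})$ satisfies $K_\sigma(0,0)\in\Sy$.
\end{thm}

\begin{proof}
Subtracting from $\Theta$ a pluriharmonic polynomial vanishing at $0$ does not change $K_\sigma(0,0)$. So we may assume that the Taylor polynomial $\varphi$ of $\Theta$ is as in Section 3. On $V=\{e^u<\sigma^{-1+\eps}\}$, with $\eps$ small, Taylor's formula gives
\[
e^{-\sigma(\Theta-\varphi)}=1+\alpha+O(\sigma^{-N}).
\]
Here $\alpha$ is a real polynomial in $\sigma,z,\bar z$, of size $O(\sigma^{-c})$. Put $a=\sum_{l<N}(-P\alpha)^l\kappa$, and let $\chi$ be a cutoff as in \S6.6.

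By Lemma \ref{loc}, $\chi a$ reproduces the value at $0$ on $A^2(G,e^{-\sigma\Theta})$ up to $O(\sigma^{C-cN})$, and $\|\db(\chi a)\|=O(\sigma^{-\infty})$. H\"ormander's estimate gives $K_\sigma(0,0)=a(0)+O(\sigma^{C-cN})$. Proposition \ref{words} completes the proof.
\end{proof}

\end{document}
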